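\documentclass[11pt,a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}

\begin{document}

\title{Mean square of the lattice remainder of a three dimensional convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\footnotetext[0]{2020 Mathematics Subject Classification: 11P21, 11L07, 11K70}
\footnotetext[0]{Key words and phrases: Lattice points in convex bodies, Mean square, Limit distribution, Theta sums, Successive minima}

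\begin{abstract}
Let $\cB\subset\R^3$ be a convex body with the origin in its interior and with real analytic boundary of
positive Gaussian curvature. Let $P(x)$ be the difference between the number of lattice points in $x\cB$ and
the volume of $x\cB$. We prove that $\int_0^TP^2(x)\,dx\sim C_{\cB}T^3$ and that $P(x)/x$ has a limit
distribution, provided only that $\cB$ is not an ellipsoid centred at the origin. For bodies defined over the
algebraic numbers we obtain an error term with a power saving. In dimensions $d\ge4$ we improve the known
bound for the mean square by a power of $T$.
\end{abstract}

\section{Introduction and statement of the results}

Let $\cB\subset\R^d$ be a compact convex set which contains the origin in its interior. We always assume that
its boundary is of class $C^\infty$ and has positive Gaussian curvature. Let
$$
F(z)=\min\{x\ge0 : z\in x\cB\},\qquad H(k)=\max_{z\in\cB}k\cdot z
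$$
be its distance function and its support function. The lattice remainder of $\cB$ is
$$
P(x):=A(x)-\vol(\cB)x^d,\qquad A(x):=\#\{m\in\Z^d: F(m)\le x\}.
$$
General accounts of its theory are given in Kr\"atzel's book \cite{Kra} and in the survey \cite{IKKN}.

Hlawka \cite{Hl} proved that $P(x)=O(x^{d-2+2/(d+1)})$ and $P(x)=\Omega(x^{(d-1)/2})$. For $d=3$ his exponent
$3/2$ was lowered to $231/158+\eps$ by Guo \cite{Guo}, and for the unit ball Bellotti and Kerr \cite{BK}
recently reached $55/42+\eps$. The expected exponent is $1+\eps$.

In the plane the average behaviour of $P(x)$ is well understood. For the disc, Cram\'er \cite{Cr} showed that
\begin{equation}\label{plane}
\int_0^TP^2(x)\,dx\sim CT^2,
\end{equation}
and Heath-Brown \cite{HB} showed that $P(x)/x^{1/2}$ has a limit distribution. Nowak \cite{No} obtained the bound
$O(T^2)$ for general $\cB\subset\R^2$, and Bleher \cite{Bl} extended both \eqref{plane} and the limit theorem to
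all such $\cB$.

In three dimensions the analogue of \eqref{plane} can fail. We call $\cB$ a \emph{centred ellipsoid} if $F^2$ is
a quadratic form, and a \emph{rational} one if this form is proportional to an integral form. For rational
centred ellipsoids in $\R^3$, Jarn\'{\i}k \cite{Ja} found that
\begin{equation}\label{Jarnik}
\int_0^TP^2(x)\,dx\sim CT^3\log T\qquad(C>0).
\end{equation}
For general bodies, M\"uller \cite{Mu} bounded this integral by $O(T^{2d-3+\eps})$ when $d\ge4$, and Iosevich,
Sawyer and Seeger \cite{ISS} proved that
\begin{equation}\label{ISS}
\int_0^TP^2(x)\,dx\ll
\begin{cases}T^3\log^2T&\mbox{if $d=3$,}\\ T^{2d-3}&\mbox{if $d\ge4$}\end{cases}
\qquad(T\ge2).
\end{equation}
Asymptotic formulas are also known for balls about a fixed Diophantine point; see Kang and Sobolev \cite{KS}.
This leaves open whether the theorems of Cram\'er and Bleher extend to the other convex bodies in $\R^3$.
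As far as we know, even the bound $O(T^3)$ has not been proved for any given body which is not an ellipsoid.

We shall settle this question for all analytic bodies other than centred ellipsoids. We work under a more
general hypothesis, which concerns the positive definite matrices
$$
Q_\xi:=\nabla^2\bigl(\tfrac12H^2\bigr)(\xi),\qquad \xi\in\Sigma:=\{\xi\in\R^d:H(\xi)=1\}.
$$
For $J\ge1$ and $\gamma>0$ let $\cR(J,\gamma)$ be the set of $\xi\in\Sigma$ such that
$\|Q_\xi-tB\|\le J^{-\gamma}$ for some real $t$ and some symmetric integral matrix $B$ with $0<\|B\|\le J$.
Our hypothesis is that there exists $\gamma>0$ for which
\begin{equation}\label{D}
\meas\cR(J,\gamma)\ll J^{-1}\qquad(J\ge1),
\end{equation}
where $\Sigma$ carries its surface measure.

Let $\kappa(k)$ be the Gaussian curvature of $\partial\cB$ at the point where $k$ is an outer normal. When
$d=3$ we put
\begin{equation}\label{constant}
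C_{\cB}:=\frac1{6\pi^2}\sum_{\substack{k,k'\in\Z^3\setminus\{0\}\\ H(k)=H(k')}}
\frac1{|k|^2|k'|^2\sqrt{\kappa(k)\kappa(k')}} .
\end{equation}

\begin{thm}
Suppose that $\cB$ satisfies \eqref{D}. If $d=3$, then the series \eqref{constant} converges and
\begin{equation}\label{main}
\int_0^TP^2(x)\,dx=C_{\cB}T^3+o(T^3).
\end{equation}
If $d\ge4$, then there is $\delta_0=\delta_0(\cB)>0$ such that
\begin{equation}\label{higher}
\int_0^TP^2(x)\,dx\ll T^{2d-3-\delta_0}\qquad(T\ge1).
\end{equation}
\end{thm}

The proof also gives the three dimensional form of Bleher's limit theorem.

\begin{cor}
Let $d=3$ and assume \eqref{D}. Then $P(x)/x$ is almost periodic in the sense of Besicovitch's class $B^2$.
If $x$ is chosen uniformly in $[1,T]$, the distribution of $P(x)/x$ converges, as $T\to\infty$, to a
probability distribution with mean $0$ and variance $3C_{\cB}$.
\end{cor}

The hypothesis can be checked geometrically. We say that a centred ellipsoid with distance function $F_0$ has
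\emph{contact of infinite order} with $\cB$ if $F-F_0$ vanishes to infinite order at some point of $\partial\cB$.

\begin{thm}
Let $d\ge3$. If no centred ellipsoid has contact of infinite order with $\cB$, then \eqref{D} holds.
In particular, the conclusions of Theorem 1 and Corollary 1 are true whenever $\partial\cB$ is real analytic and
$\cB$ is not a centred ellipsoid.
\end{thm}

No arithmetic assumption is made in Theorem 2. For algebraic bodies we can say more: Jarn\'{\i}k's ellipsoids
are the only exceptions, and the error term in \eqref{main} saves a power of $T$.

\begin{thm}
Let $d=3$, and suppose that $\cB$ is described by finitely many polynomial inequalities with real algebraic
coefficients. If $\cB$ is not a rational centred ellipsoid, then there is $\delta_0=\delta_0(\cB)>0$ such that
$$
\int_0^TP^2(x)\,dx=C_{\cB}T^3+O(T^{3-\delta_0})\qquad(T\ge1).
$$
\end{thm}

Let us describe the difficulty when $d=3$. There are about $K^3$ frequencies $H(k)$ of size $K$, and they enter
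$P(x)/x$ with amplitudes about $K^{-2}$. As in \cite{Mu, ISS}, their spacing can be studied through the polar
body. This shows that $O(K^{4+\eps})$ pairs lie within $1/K$ of each other, so that each dyadic range contributes
$O(K^\eps)$ to the variance. For the unit ball each range does contribute $\gg1$. Our main task is to replace
$K^\eps$ by a negative power of $K$, which is done in Lemma 3.

For this we cut the cone $H(k)=H(k')$ into pieces on which it can be replaced by a quadric. The theta sum of
each piece is treated by the method of G\"otze \cite{Go}, with a mean value theorem of Buterus, G\"otze, Hille and
Margulis \cite{BGHM} which builds on Eskin, Margulis and Mozes \cite{EMM}. For a centred ellipsoid the cone is
itself a quadric, and one is in the situation of \cite{BGHM}. In general both the quadric and the lattice change
from piece to piece. The new steps are Lemmas 5 and 6, which show that few of the lattices are badly shaped and
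that few of the quadrics are nearly rational. Lattices attached to small pieces of a manifold were used by Elkies
\cite{El} and Beresnevich \cite{Be}. Smith \cite{Sm} combined second order approximation with Ratner's theorems
to obtain lower bounds for rational points near hypersurfaces other than rational quadrics.

We write $e(x)=e^{2\pi ix}$ and $Q[z]=z\cdot Qz$. From now on $d\ge3$. Implied constants may depend on $\cB$, on
$\eps$, and on exponents and cut-off functions which have been fixed. In an exponent, $C$ denotes a constant
depending only on $d$, not always the same one.


\section{A Tong-type formula for $P(x)$}

We use Tong's device \cite{Tong} of comparing the error term with a very short average of itself, and of
estimating both the difference and the tail of the dual sum only in mean square. See Cao, Tanigawa and Zhai
\cite{CTZ} for this decomposition in a problem which, like ours, differs from its dual.

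Fix a smooth function $\rho:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and a
non-negative $\phi\in C_c^\infty(-1,1)$ with integral $1$. Let $0<\vartheta<1/4$ be fixed, let $T$ be large, and put
$$
\delta=T^{-1-\vartheta},\qquad \widetilde f(x)=\int f(x+\delta y)\phi(y)\,dy .
$$
By the method of stationary phase (\cite{Hl}, \cite[Section 7.7]{Ho}) we have, for $|k|\ge1$,
\begin{equation}\label{FT}
\int_{\cB}e(k\cdot z)\,dz=\sum_{j=0}^{d-1}\Bigl(c_j(k)e(H(k))+\overline{c_j(-k)e(H(-k))}\Bigr)
+O\bigl(|k|^{-\frac{d+1}2-d}\bigr).
\end{equation}
Here $c_j$ is smooth on $\R^d\setminus\{0\}$ and positively homogeneous of degree $-\frac{d+1}2-j$, and
$$
c_0(k)=-\frac1{2\pi|k|^2\sqrt{\kappa(k)}}\qquad\mbox{if $d=3$.}
$$
For $K\ge1$ define
$$
U_K(x)=2\Re\sum_{j=0}^{d-1}x^{\frac{d-1}2-j}\sum_{k\in\Z^d\setminus\{0\}}\rho\Bigl(\frac{H(k)}K\Bigr)c_j(k)e(xH(k)).
$$

\begin{lem}
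Let $1\le N\le T^{1/4}$ and $T\le x\le2T$. Then
$$
P(x)=R_1(x)+R_2(x)+R_3(x)+O(1),
$$
where
$$
R_1=\widetilde U_N,\qquad R_2=\sum_K\bigl(\widetilde U_K-\widetilde U_{K/2}\bigr),\qquad R_3=P-\widetilde P,
$$
and $K$ runs over those of the numbers $2N,4N,8N,\ldots$ which do not exceed $T^{1+2\vartheta}$.
\end{lem}

\proof
The number $\widetilde A(x)$ is the sum over $\Z^d$ of a smooth function of compact support. Poisson's formula gives
$$
\widetilde P(x)=\sum_{k\ne0}\int\phi(y)(x+\delta y)^d\int_{\cB}e\bigl((x+\delta y)k\cdot z\bigr)\,dz\,dy .
$$
We insert \eqref{FT}, whose error term contributes $O(1)$. Let $K_0>T^{1+2\vartheta}/2$ be the largest value of $K$.
Integration by parts in $y$ shows that each of the other terms is $O_\ell(T^d(\delta|k|)^{-\ell})$ for every $\ell$.
Hence we may insert the factor $\rho(H(k)/K_0)$ at a cost of $O(1)$. What remains is $\widetilde U_{K_0}=R_1+R_2$.
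\qed

\medskip

To estimate $R_2$ and $R_3$ we need the spacing function
$$
\cN_H(K,\Delta)=\#\{(k,k')\in\Z^d\times\Z^d: H(k),H(k')\le K,\ |H(k)-H(k')|\le\Delta\},
$$
and the function $\cN_F$ defined in the same way. If we sort the values $H(k)$ into consecutive intervals of
length $\Delta>0$ and apply Cauchy's inequality, we get
\begin{equation}\label{doubling}
\cN_H(K,\ell\Delta)\ll\ell\,\cN_H(K,\Delta)\qquad(\ell\ge1).
\end{equation}

\begin{lem}
For $K\ge1$ we have $\cN_F(K,1/K)+\cN_H(K,1/K)\ll K^{2d-2+\eps}$.
\end{lem}

\proof
If a pair is counted by $\cN_F(K,1/K)$, then both of its values lie in $(x,x+2/K]$ for a set of $x$ of measure at
least $1/K$. Putting $A(x)=0$ for $x<0$, we find from \eqref{ISS} that
\begin{align*}
\cN_F(K,1/K)&\le K\int_{-2}^K\bigl(A(x+2/K)-A(x)\bigr)^2dx\\
&\ll K^{2d-2}+K\int_0^{K+2}P^2(x)\,dx\ll K^{2d-2+\eps}.
\end{align*}
The polar body $\{H\le1\}$ also has smooth boundary of positive curvature, and its distance function is $H$. So
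the same bound holds for $\cN_H$.
\qed

\medskip

For a fixed $w\in C_c^\infty(\R^d\setminus\{0\})$ let
$$
S_K(t)=\sum_{k\in\Z^d}w(k/K)e(tH(k)).
$$
The following estimate is the main step of the paper. Its proof occupies Section 3.

\begin{lem}
Assume \eqref{D}. There is $\eta=\eta(\cB)\in(0,1/4)$ such that, for every fixed $w$ and all $K\ge1$,
\begin{equation}\label{key}
\int_T^{2T}|S_K(t)|^2dt\ll TK^{2d-2-\eta}\qquad(T\ge K^{1-\eta})
\end{equation}
and
\begin{equation}\label{pairs}
\cN_H(K,K^{-1-2\eta})\ll K^{2d-2-\eta}.
\end{equation}
\end{lem}


\section{Mean square of $S_K(t)$}

We first recall some geometry of numbers. Let $\Lambda\subset\R^m$ be a lattice with successive minima
$\lambda_1\le\cdots\le\lambda_m$ and with dual lattice $\Lambda^*$. Let $\alpha(\Lambda)\ge1$ be the largest of the
reciprocals of the covolumes of its sublattices of all ranks, where $\{0\}$ has covolume $1$. The theorems of
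Minkowski and Mahler \cite[Chapter VIII]{Ca} give
\begin{gather}
\alpha(\Lambda)\asymp\prod_{i}\max(1,1/\lambda_i),\qquad
\#\{v\in\Lambda:|v|\le s\}\asymp\prod_{i}\max(1,s/\lambda_i),\label{Mink}\\
1\le\lambda_i(\Lambda)\lambda_{m+1-i}(\Lambda^*)\ll1.\label{Mahler}
\end{gather}
If $\Lambda$ has covolume $1$, then $\alpha(\Lambda^*)=\alpha(\Lambda)$, and therefore
\begin{equation}\label{round}
\alpha(\Lambda)^{-1}\le\lambda_i(\Lambda),\ \lambda_i(\Lambda^*)\ll\alpha(\Lambda)\qquad(1\le i\le m).
\end{equation}
We also have $\alpha(g\Lambda)\le\max(1,\|g^{-1}\|)^m\alpha(\Lambda)$ for every invertible matrix $g$.

Put $n=2d$. The group $SL_2(\R)$ acts on $\R^n\times\R^n=\R^2\otimes\R^n$. Let $D_L=\operatorname{diag}(L,1/L)$.
The next lemma is the mean value theorem of Buterus, G\"otze, Hille and Margulis \cite{BGHM}; it is also quoted in
this form in \cite[Section 3]{Sa}.

\begin{lem}
Let $\beta>2/n$. For $L\ge1$ and every lattice $\Gamma\subset\R^{2n}$ of covolume $1$,
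$$
\int_{SO(2)}\alpha(D_L\varkappa\Gamma)^\beta d\varkappa\ll_{\beta,n}\alpha(\Gamma)^\beta L^{\beta n-2}.
$$
\end{lem}


\subsection{The lattices $\Lambda_X(\omega)$}

The functions $H^2/2$ and $F^2/2$ are Legendre transforms of each other. For $\xi\in\Sigma$ put
$\xi_*=\nabla H(\xi)$. The map $\xi\mapsto\xi_*$ is a diffeomorphism of $\Sigma$ onto $\partial\cB$ with inverse
$\nabla F$. By Euler's identity, $\xi\cdot\xi_*=1$ and $Q_\xi\xi=\xi_*$.

For $\omega=(\xi,\xi')\in\Omega:=\Sigma\times\Sigma$ we define a symmetric matrix of order $n$ and four vectors in
$\R^n$ by
\begin{gather*}
\bQ=\operatorname{diag}(Q_\xi,-Q_{\xi'}),\qquad p=(\xi,\xi'),\qquad r=\tfrac12(\xi,-\xi'),\\
\nu=\bQ p=(\xi_*,-\xi'_*),\qquad \mu=\bQ r=\tfrac12(\xi_*,\xi'_*).
\end{gather*}
Thus $p$ generates a ray of the cone $H(k)=H(k')$, and $\nu$ is normal to the cone along this ray. We have
$\mu\cdot p=\nu\cdot r=1$ and $\mu\cdot r=\nu\cdot p=0$. Hence every $z\in\R^n$ can be written uniquely as
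\begin{equation}\label{decomp}
z=ap+u+br,\qquad a=\mu\cdot z,\quad b=\nu\cdot z,\quad u\in\xi_*^\perp\times\xi_*'^\perp,
\end{equation}
and then $|z|\asymp|a|+|u|+|b|$ and $\bQ[z]=2ab+\bQ[u]$. For $X\ge1$ define $g_X=g_X(\omega)$ and
$\Lambda_X(\omega)$ by
$$
g_Xz=X^{-1}ap+u+Xbr,\qquad \Lambda_X(\omega)=g_X\Z^n .
$$
Clearly
\begin{equation}\label{g}
\det g_X=1,\quad g_Xg_Y=g_{XY},\quad g_X^\tr\bQ g_X=\bQ,\quad g_X=Xr\nu^\tr+O(1).
\end{equation}

We need two further properties. The first is that
\begin{equation}\label{stable}
\|g_X(\omega)g_X(\omega_0)^{-1}\|\ll1\qquad\mbox{if $|\omega-\omega_0|\ll1/X$.}
\end{equation}
Indeed, if $|g_X(\omega_0)z|\le1$, then $z=ap_0+u_0+br_0$ with $a\ll X$, $u_0\ll1$ and $b\ll1/X$. So $z=ap+O(1)$.
Taylor's formula for $H$ gives $\xi_*\cdot\xi_0=1+O(X^{-2})$, and likewise for $\xi'$. Hence $\nu\cdot p_0\ll X^{-2}$.
Also $\nu\cdot u_0=(\nu-\nu_0)\cdot u_0\ll1/X$. Thus $\nu\cdot z\ll1/X$, and $g_X(\omega)z\ll1$.

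The second is a duality. Let $\iota(z,z')=(z,-z')$. If we carry out the same construction with $F$ in place of $H$,
at the point $(\xi_*,\xi_*')$, then $p,r,\nu,\mu$ are replaced by $\iota\nu,\iota\mu,\iota p,\iota r$. Since
$g_X=I+(X^{-1}-1)p\mu^\tr+(X-1)r\nu^\tr$, the matrix $g_X$ is replaced by $\iota g_X^{-\tr}\iota$. Therefore
\emph{$\iota\Lambda_X(\omega)^*$ is the corresponding lattice for the polar body}.

\begin{lem}
For $X\ge1$ we have
$$
\int_\Omega\alpha(\Lambda_X(\omega))^{5/4}d\omega\ll X^\eps .
$$
\end{lem}

\proof
We first show that, if $s>0$ is less than a small constant, then
\begin{equation}\label{short}
\meas\{\omega:\lambda_1(\Lambda_X(\omega))\le s\}\ll s^{2d-2}X^\eps .
\end{equation}
Suppose that $|g_Xz|\le s$ for some non-zero $z=(m,m')\in\Z^n$. In \eqref{decomp} we then have $a\ll X$, $u\ll s$ and
$b\ll s/X$, so that
$$
m=a\xi+O(s),\qquad m'=a\xi'+O(s).
$$
As $z\ne0$, we may assume after a change of sign that $a\gg1$. It follows that $H(m)\asymp H(m')\asymp a$, and that
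$\xi$ and $\xi'$ lie within $O(s/a)$ of $m/H(m)$ and $m'/H(m')$. Moreover $H(m)=\xi_*\cdot m+O(1/a)$ by Taylor's
formula, and similarly for $m'$. Hence
$$
H(m)-H(m')=b+O(1/a)\ll1/a .
$$
By Lemma 2 and \eqref{doubling} there are $O(Y^{2d-2+\eps})$ possible vectors $z$ with $H(m)\asymp Y$. Each of them
confines $\omega$ to a set of measure $O((s/Y)^{2d-2})$. We get \eqref{short} by summing over dyadic values
$1\ll Y\ll X$.

Now let $\Lambda=\Lambda_X(\omega)$ and $\alpha(\Lambda)\ge Z$, where $Z$ is large. By \eqref{Mahler}, at least one of
$\Lambda$ and $\Lambda^*$ satisfies $\lambda_{d+1}\ge1$. For that lattice \eqref{Mink} gives $\lambda_1\ll Z^{-1/d}$.
Applying \eqref{short} to $\cB$ and to its polar body, we obtain
$$
\meas\{\omega:\alpha(\Lambda_X(\omega))\ge Z\}\ll Z^{-(2d-2)/d}X^\eps\le Z^{-4/3}X^\eps .
$$
Since $5/4<4/3$, the lemma follows.
\qed


\subsection{Estimation of the exceptional set}

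For the rest of this section $K$ is large, and
$$
L=K^{1/3},\qquad X=L^2,\qquad Z=L^\sigma,\qquad\Lambda=\Lambda_X(\omega),
$$
where $\sigma>0$ is a small constant. For real $\tau$ we consider the lattice
$$
\Gamma_\tau=\Gamma_\tau(\omega)=\bigl\{\bigl(L(l+\tau\bQ h),\,h/L\bigr):h\in\Lambda,\ l\in\Lambda^*\bigr\}\subset\R^{2n}.
$$
Let $\cE$ be the set of $\omega\in\Omega$ such that $\alpha(\Gamma_\tau(\omega))>L^n/Z$ for some $\tau\in[1/Z,Z]$.

\begin{lem}
Assume \eqref{D}. If $\sigma$ is sufficiently small in terms of $d$ and $\gamma$, then $\meas\cE\ll1/Z$.
\end{lem}

\proof
In this proof $U\lesssim V$ means $|U|\ll Z^CV$. By Lemma 5, the set of $\omega$ for which
$\alpha(\Lambda_Y(\omega))>Z$, either for $Y=X$ or for some power of two $1\le Y\le X$, has measure
$O(X^\eps Z^{-5/4})=O(1/Z)$. We discard this set. Let $\omega$ be one of the remaining points of $\cE$, and let $\tau$
be as in the definition of $\cE$.

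\medskip

(Step 1) We construct an integral quadratic form. The symplectic form $v_1\cdot v_2'-v_2\cdot v_1'$ takes the integer
values $l\cdot h'-h\cdot l'$ on $\Gamma_\tau$, and it does not vanish identically on any subspace of dimension $n+1$.
Hence $\lambda_{n+1}(\Gamma_\tau)\ge1$. By \eqref{round} we have $\lambda_1(\Gamma_\tau)\ge1/(LZ)$. So \eqref{Mink} gives
$$
L^n/Z\ll(LZ)^{n-1}\max\bigl(1,1/\lambda_n(\Gamma_\tau)\bigr),
$$
and therefore $\lambda_n(\Gamma_\tau)\lesssim1/L$. Thus there are $n$ linearly independent pairs
$(h_i,l_i)\in\Lambda\times\Lambda^*$ with
\begin{equation}\label{hl}
h_i\lesssim1,\qquad l_i+\tau\bQ h_i\lesssim1/X .
\end{equation}

The $h_i$ are themselves independent. To see this, take $n$ independent vectors of $\Lambda^*$ of length $O(Z)$. Their
scalar products with the $h_i$ are integers $\lesssim1$. If the $h_i$ were dependent, Cramer's rule would give a
non-trivial relation $\sum m_ih_i=0$ with integers $m_i\lesssim1$. Then $\sum m_il_i$ would be a non-zero vector of
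$\Lambda^*$ of length $\lesssim1/X$. This contradicts \eqref{round} if $\sigma$ is small.

So the $h_i$ generate a sublattice of $\Lambda$ of index $D=|\det(h_1,\ldots,h_n)|\lesssim1$. Define a matrix $G$ by
$Gh_i=-Dl_i$. Then $G\Lambda\subset\Lambda^*$, and $\|G-D\tau\bQ\|\lesssim1/X$ by \eqref{hl}. It follows that
$B:=g_X^\tr(G+G^\tr)g_X$ is a symmetric integral matrix. By \eqref{g} it has the form
\begin{equation}\label{B}
B=t\bQ+g_X^\tr Eg_X,\qquad \|E\|\lesssim1/X,\qquad 1/Z\le t=2D\tau\lesssim1 .
\end{equation}

\medskip

(Step 2) We count the matrices $B$. Put $s=X^2E[r]$, so that $s\lesssim X$. For $1\le Y\le X$ we get from \eqref{g}
and \eqref{B}
\begin{equation}\label{BY}
g_Y^{-\tr}Bg_Y^{-1}=t\bQ+g_{X/Y}^\tr Eg_{X/Y}=sY^{-2}\nu\nu^\tr+O(Z^C).
\end{equation}
Now let $Y$ be the largest power of two with $Y^2\le1+|s|$. Then $Y\le X$, and the matrix \eqref{BY} has norm
$\lesssim1$. We claim that, as $\omega$ varies,
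\begin{equation}\label{count}
\mbox{the number of matrices $B$ which occur with a given $Y$ is $\lesssim Y^{2d-2}$.}
\end{equation}
Cover $\Omega$ by $O(Y^{2d-2})$ balls of radius $1/Y$. In each ball which contains a point that has not been discarded,
fix such a point $\omega_0$. If $B$ arises from a point of this ball, then by \eqref{stable} the matrix
$g_Y(\omega_0)^{-\tr}Bg_Y(\omega_0)^{-1}$ has norm $\lesssim1$. Its bilinear form is integral on $\Lambda_Y(\omega_0)$.
By \eqref{round} we can fix $n$ independent vectors of length $O(Z)$ in that lattice. The values of the form on these
vectors are integers $\lesssim1$, and they determine $B$. This proves \eqref{count}.

\medskip

Write $B_{11}$ and $B_{12}$ for the upper left and upper right $d\times d$ blocks of $B$. Let $\Pi$ and $\Pi'$ be the
orthogonal projections of $\R^d$ onto $\xi_*^\perp$ and $\xi_*'^\perp$. Since $g_X$ is the identity on
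$\xi_*^\perp\times\xi_*'^\perp$, it follows from \eqref{B} that
\begin{equation}\label{blocks}
\|\Pi B_{12}\Pi'\|\lesssim1/X,\qquad\|\Pi(B_{11}-tQ_\xi)\Pi\|\lesssim1/X .
\end{equation}

\medskip

(Step 3) Suppose that $B_{12}\ne0$. Then $\|B_{12}\|\ge1$, while \eqref{BY} with $1$ in place of $Y$ gives
$B_{12}=-s\,\xi_*\xi_*'^{\tr}+O(Z^C)$. Hence $Y^2\lesssim\|B_{12}\|$.

We fix $Y$ and $B$, and estimate the measure of the corresponding $\omega$. Every matrix $V$ has a unit vector $v$ such
that $\|WV\|\ge\|V\|\,|Wv|$ for all matrices $W$, namely a left singular vector for its largest singular value. We
use this for $V=B_{12}$ and then for $V=(\Pi B_{12})^\tr$. This gives unit vectors $v$ and $v'$, the first depending
only on $B$ and the second only on $B$ and $\xi$, such that
$$
\|\Pi B_{12}\Pi'\|\ge\|B_{12}\|\,|\Pi v|\,|\Pi'v'| .
$$
So \eqref{blocks} implies $|\Pi v|\,|\Pi'v'|\lesssim(XY^2)^{-1}$. The map $\xi\mapsto\xi_*/|\xi_*|$ is a diffeomorphism onto
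the unit sphere, so that $\meas\{\xi:|\Pi v|\le y\}\ll y^{d-1}$ uniformly for unit vectors $v$. Integrating first over
$\xi'$ and then over $\xi$, we find that $\omega$ lies in a set of measure
$$
\lesssim\int_\Sigma\min\Bigl(1,\bigl(XY^2|\Pi v|\bigr)^{1-d}\Bigr)d\xi\ll(XY^2)^{1-d}\log X .
$$
We multiply this by \eqref{count} and sum over $Y$. The total measure in this case is $\lesssim X^{1-d}\log^2X$, which is
$O(1/Z)$ if $\sigma$ is small.

\medskip

(Step 4) Suppose that $B_{12}=0$. By \eqref{B},
$$
(B-t\bQ)p=X^{-1}g_X^\tr Ep\lesssim1/X .
$$
The first $d$ coordinates of this vector form $(B_{11}-tQ_\xi)\xi$. The matrix $B_{11}-tQ_\xi$ is symmetric, and the
decomposition $\R^d=\R\xi\oplus\xi_*^\perp$ has bounded projections. Together with \eqref{blocks} this shows that
$\|B_{11}-tQ_\xi\|\lesssim1/X$. Hence for $J=Z^C$, with a suitable $C\ge1$, we have
$$
0<\|B_{11}\|\le J,\qquad\|Q_\xi-t^{-1}B_{11}\|\le J/X .
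$$
If $\sigma$ is small, then $J/X\le J^{-\gamma}$, so that $\xi\in\cR(J,\gamma)$. By \eqref{D} these $\omega$ form a set of
measure $O(1/J)=O(1/Z)$.
\qed


\subsection{Reduction to theta sums}

We fix $\sigma<1$ as in Lemma 6. Let $1\le M\le Z^{1/2}$ and $K/M\le T\le KM$.

\begin{lem}
We have
$$
\int_T^{2T}|S_K(t)|^2dt\ll1+M^CKX^{2d-2}L^d\int_\Omega\int_{\tau\asymp T/K}\alpha(\Gamma_\tau(\omega))^{1/2}d\tau\,d\omega .
$$
\end{lem}

\proof
Take a non-negative $\psi\in C_c^\infty(0,\infty)$ with $\psi=1$ on $[1,2]$, and abbreviate $H=H(k)$, $H'=H(k')$. The
left hand side is at most
$$
I:=\sum_{k,k'}w(k/K)\overline{w(k'/K)}\int\psi(t/T)e\bigl(t(H-H')\bigr)dt .
$$
Since $T/L\ge K^{1/2}$, we may insert the factor $\rho(L|H-H'|)$ with an error $O(1)$. For $\xi,\zeta\in\Sigma$ put
$$
\chi_\xi(\zeta)=\rho(X|\zeta-\xi|)\Big/\Bigl(X^{d-1}\int_\Sigma\rho(X|\zeta-\xi_1|)\,d\xi_1\Bigr).
$$
The denominator is $\asymp1$, the derivatives of order $j$ in $\zeta$ are $O(X^j)$, and
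$X^{d-1}\int_\Sigma\chi_\xi(\zeta)\,d\xi=1$. We insert this identity for $\zeta=k/H$ and for $\zeta=k'/H'$, and substitute
$t=\tau(H+H')/2$. This gives
\begin{equation}\label{I}
I=KX^{2d-2}\int_\Omega\int_{\tau\asymp T/K}\theta(\omega,\tau)\,d\tau\,d\omega+O(1),
\end{equation}
where
$$
\theta(\omega,\tau)=\sum_{z=(k,k')\in\Z^n}\Psi(z)\,e\Bigl(\frac\tau2(H^2-H'^2)\Bigr)
$$
and
\begin{align*}
\Psi(z)={}&w(k/K)\overline{w(k'/K)}\,\chi_\xi(k/H)\chi_{\xi'}(k'/H')\\
&\times\rho(L|H-H'|)\,\frac{H+H'}{2K}\,\psi\Bigl(\frac{\tau(H+H')}{2T}\Bigr).
\end{align*}

On the support of $\Psi$ we can write
$$
k=K(a_1\xi+u_1/X),\qquad k'=K(a_2\xi'+u_2/X),
$$
with $a_1,a_2\asymp1$, $u_1\in\xi_*^\perp$, $u_2\in\xi_*'^\perp$ and $u_1,u_2\ll1$. Since $K=LX$, the vector $y=L^{-1}g_Xz$ is
$$
y=ap+(u_1,u_2)+br,\qquad a=\tfrac12(a_1+a_2),\quad b=X^2(a_1-a_2).
$$
In particular $a_1,a_2,u_1,u_2$ are linear functions of $y$ with bounded coefficients. Let $O^*(1)$ stand for a function
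of $a_1,a_2,u_1,u_2$ which, together with each of its derivatives, is bounded uniformly in $K$ and $\omega$ in the above
range. We expand about $a_1\xi$ by Taylor's formula with integral remainder, and use homogeneity. The result is
\begin{gather*}
H=K\bigl(a_1+X^{-2}O^*(1)\bigr),\qquad k/H=\xi+X^{-1}O^*(1),\\
H^2=Q_\xi[k]+K^2X^{-3}O^*(1),
\end{gather*}
and similarly for $k'$. As $LK=X^2$ and $K^2=X^3$, we get
$$
L(H-H')=b+O^*(1),\qquad H^2-H'^2=\bQ[z]+O^*(1).
$$
The first formula shows that $b\ll1$ on the support of $\Psi$. Hence
$$
W(y):=\Psi(z)\,e\Bigl(\frac\tau2\bigl(H^2-H'^2-\bQ[z]\bigr)\Bigr)
$$
is supported in $|y|\ll1$, and its derivatives of order $j$ are $O(M^j)$. Since $g_X$ preserves $\bQ$, we have
$$
\theta(\omega,\tau)=\sum_{v\in\Lambda}W(v/L)\,e\Bigl(\frac\tau2\bQ[v]\Bigr).
$$

Now we apply Weyl's differencing, and then Poisson's formula on $\Lambda$:
\begin{align*}
|\theta(\omega,\tau)|^2
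&\le\sum_{\substack{h\in\Lambda\\ h\ll L}}\Bigl|\sum_{v\in\Lambda}W\Bigl(\frac{v+h}L\Bigr)\overline{W\Bigl(\frac vL\Bigr)}
e(\tau\bQ h\cdot v)\Bigr|\\
&\ll M^{2n+1}L^n\sum_{\substack{h\in\Lambda\\ h\ll L}}\sum_{l\in\Lambda^*}\bigl(1+L|l+\tau\bQ h|\bigr)^{-2n-1}\\
&\ll M^{2n+1}L^n\sum_{v\in\Gamma_\tau}(1+|v|)^{-2n-1}.
\end{align*}
By \eqref{Mink}, $\Gamma_\tau$ has $O(s^{2n}\alpha(\Gamma_\tau))$ points of length at most $s$ when $s\ge1$. So the last sum
is $O(\alpha(\Gamma_\tau))$, and the lemma follows from \eqref{I}.
\qed


\subsection{Proof of Lemma 3}

We may assume that $K$ is large. The map $(v_1,v_2)\mapsto(v_1,\bQ v_2)$ and its inverse are bounded, and it takes
$\Gamma_\tau$ to
$$
D_L\begin{pmatrix}1&\tau\\0&1\end{pmatrix}\Gamma,\qquad\Gamma=\Lambda^*\times\bQ\Lambda .
$$
The lattice $\Gamma$ has covolume $\asymp1$, so Lemma 4 applies to it after a bounded dilation. By \eqref{Mink},
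$\alpha(\Gamma)\asymp\alpha(\Lambda)^2$. Furthermore
$$
\begin{pmatrix}1&\tau\\0&1\end{pmatrix}=V_\tau\varkappa_\tau,\qquad
V_\tau=\frac1{\sqrt{1+\tau^2}}\begin{pmatrix}1+\tau^2&0\\\tau&1\end{pmatrix},
$$
where $\varkappa_\tau$ is the rotation through the angle $-\arctan\tau$. The matrix $D_LV_\tau D_L^{-1}$ and its inverse have
norm $O(1+|\tau|)$. Hence Lemma 4 gives
\begin{equation}\label{taumean}
\int_{|\tau|\ll M}\alpha(\Gamma_\tau)^\beta d\tau\ll M^C\alpha(\Lambda)^{2\beta}L^{2d\beta-2}
\qquad\bigl(\beta=\tfrac25\ \mbox{or}\ \tfrac12\bigr).
\end{equation}
Both values of $\beta$ are allowed because $n\ge6$.

The range $\tau\asymp T/K$ in Lemma 7 is contained in $[1/Z,Z]$. So for $\omega\notin\cE$ we have
$\alpha(\Gamma_\tau)^{1/2}\le(L^{2d}/Z)^{1/10}\alpha(\Gamma_\tau)^{2/5}$, and we use \eqref{taumean} with $\beta=2/5$. For
$\omega\in\cE$ we use $\beta=1/2$. By H\"older's inequality and Lemmas 5 and 6, the double integral in Lemma 7 is
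\begin{align*}
&\ll M^CL^{d-2}\Bigl(Z^{-1/10}\int_\Omega\alpha(\Lambda)^{4/5}d\omega+\int_{\cE}\alpha(\Lambda)\,d\omega\Bigr)\\
&\ll M^CL^{d-2}K^\eps\bigl(Z^{-1/10}+Z^{-1/5}\bigr).
\end{align*}
Since $XL=K$, it follows that
$$
\int_T^{2T}|S_K(t)|^2dt\ll M^CK^{2d-1-\sigma/30+\eps}.
$$
We take $M=K^{2\eta}$, where $\eta>0$ is sufficiently small in terms of $\sigma$ and $d$. Then
\begin{equation}\label{critical}
\int_T^{2T}|S_K(t)|^2dt\ll K^{2d-1-2\eta}\qquad(K^{1-\eta}\le T\le K^{1+2\eta}),
\end{equation}
which contains \eqref{key} for these $T$.

Next we use two standard inequalities, which follow by integration against Fej\'er's kernel and its transform. For
finitely many real $x_i$ and complex $b_i$,
\begin{equation}\label{Fejer}
\int_{-U}^U\Bigl|\sum_ib_ie(tx_i)\Bigr|^2dt\ll U\sum_{|x_i-x_j|\le1/U}|b_ib_j|,
\end{equation}
and the reverse inequality holds if all $b_i\ge0$. By \eqref{Fejer}, \eqref{doubling} and Lemma 2 we have
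$\int_{-K}^K|S_K(t)|^2dt\ll K^{2d-1+\eps}$. Choose $w\ge0$ with $w=1$ on $\{1/4\le H\le1\}$. Adding \eqref{critical} over
dyadic values of $T$, we get
$$
\int_{|t|\le K^{1+2\eta}}|S_K(t)|^2dt\ll K^{2d-1+\eps}.
$$
By the reverse of \eqref{Fejer}, there are $O(K^{2d-2-\eta})$ pairs with $K/4\le H(k),H(k')\le K$ and
$|H(k)-H(k')|\le K^{-1-2\eta}$. We obtain \eqref{pairs} by applying this to $K,K/2,K/4,\ldots$ and adding.

Finally, for any $w$ and $T>K^{1+2\eta}$, the bound \eqref{key} follows from \eqref{Fejer}, \eqref{doubling} and
\eqref{pairs}. \qed


\section{Mean square of $P(x)$}

We assume \eqref{D}, take $\eta$ from Lemma 3, and apply Lemma 1 with $\vartheta=\eta/(4d)$.


\subsection{Evaluation of $\int_T^{2T}R_2^2(x)\,dx$ and $\int_T^{2T}R_3^2(x)\,dx$}

By homogeneity,
$$
U_K(x)-U_{K/2}(x)=2\Re\sum_{j=0}^{d-1}x^{\frac{d-1}2-j}K^{-\frac{d+1}2-j}S_{K,j}(x),
$$
where $S_{K,j}$ is the sum $S_K$ with the weight $w=(\rho(H)-\rho(2H))c_j$. For $K\le T^{1+2\vartheta}$ and large $T$ we
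have $K^{1-\eta}\le T/2$. So \eqref{key} applies on $[T/2,4T]$, and Minkowski's inequality gives
$$
\Bigl(\int_T^{2T}R_2^2(x)\,dx\Bigr)^{1/2}\ll T^{d/2}\sum_KK^{(d-3-\eta)/2}.
$$
The sum is dominated by its first term if $d=3$ and by its last term if $d\ge4$. In the latter case
$(1+2\vartheta)(d-3-\eta)\le d-3-\eta/2$. Therefore
\begin{equation}\label{R2}
\int_T^{2T}R_2^2(x)\,dx\ll
\begin{cases}T^3N^{-\eta}&\mbox{if $d=3$,}\\T^{2d-3-\eta/2}&\mbox{if $d\ge4$.}\end{cases}
\end{equation}

From the definition of $R_3$ we have
$$
R_3(x)\ll\#\{m\in\Z^d:|F(m)-x|\le\delta\}+\delta T^{d-1}.
$$
Hence by Lemma 2,
\begin{equation}\label{R3}
\int_T^{2T}R_3^2(x)\,dx\ll\delta\,\cN_F(3T,2\delta)+\delta^2T^{2d-1}\ll T^{2d-3-\vartheta/2}.
\end{equation}


\subsection{Evaluation of the main term}

Let $d=3$, and put
$$
f_N(x)=2\sum_{k\ne0}\rho\Bigl(\frac{H(k)}N\Bigr)c_0(k)\cos(2\pi xH(k)).
$$
The terms of $U_N(x)$ with $j=0$ add up to $xf_N(x)$, whose derivative is $O(TN^2)$ for $x\asymp T$. The other terms
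contribute $O(\log2N)$. Since $\delta T\le1$, it follows that
\begin{equation}\label{R1}
R_1(x)=xf_N(x)+O(N^2).
\end{equation}

Let $\Delta_N$ be the largest number in $(0,1]$ such that any two distinct values $H(k)\le2N$, with $k\in\Z^3$, differ by
at least $\Delta_N$. The value $H(0)=0$ is included here. We expand $f_N^2$ and integrate the oscillating terms by parts.
The sum of $|c_0(k)|$ over $0<H(k)\le2N$ is $O(N)$, so we get
$$
\int_T^{2T}x^2f_N^2(x)\,dx=\frac{14}3T^3\sum_{H(k)=H(k')>0}\rho\Bigl(\frac{H(k)}N\Bigr)^2c_0(k)c_0(k')
+O\Bigl(\frac{T^2N^2}{\Delta_N}\Bigr).
$$
By \eqref{pairs}, the terms of \eqref{constant} with $H(k)\asymp K$ add up to $O(K^{-\eta})$. Hence that series converges, and
\begin{equation}\label{fN}
\int_T^{2T}x^2f_N^2(x)\,dx=7C_{\cB}T^3+O\bigl(T^3N^{-\eta}+T^2N^2\Delta_N^{-1}\bigr).
\end{equation}


\subsection{Proofs of Theorem 1 and Corollary 1}

If $d\ge4$, we take $N=1$. Then $\int_T^{2T}R_1^2(x)\,dx\ll T^d\le T^{2d-4}$. So \eqref{higher} follows from Lemma 1,
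\eqref{R2} and \eqref{R3} by summing over dyadic intervals.

Let $d=3$. Lemma 1, \eqref{R2}, \eqref{R3} and \eqref{R1} show that
\begin{equation}\label{B2}
\int_T^{2T}\bigl(P(x)-xf_N(x)\bigr)^2dx\ll T^3\bigl(N^{-\eta}+T^{-\vartheta/2}\bigr)\qquad(1\le N\le T^{1/4}).
\end{equation}
If in addition $N^2\le T\Delta_N$, then \eqref{fN}, \eqref{B2} and Cauchy's inequality give
\begin{equation}\label{final}
\int_T^{2T}P^2(x)\,dx=7C_{\cB}T^3+O\bigl(T^3N^{-\eta/2}+T^{3-\vartheta/4}+T^2N^2\Delta_N^{-1}\bigr).
\end{equation}
We let first $T\to\infty$ and then $N\to\infty$. This shows that the left hand side is $(7C_{\cB}+o(1))T^3$. Replacing $T$
by $T/2,T/4,\ldots$ and adding, we obtain \eqref{main}. Theorem 1 is proved.

By dyadic summation, \eqref{B2} also gives
$$
\limsup_{T\to\infty}\frac1T\int_1^T\Bigl(\frac{P(x)}x-f_N(x)\Bigr)^2dx\ll N^{-\eta},
$$
which is the almost periodicity asserted in Corollary 1. The rest is a standard argument (cf.\ \cite{Bl, HB}). By the
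Kronecker--Weyl theorem the distribution of the trigonometric polynomial $f_N$ on $[1,T]$ converges. As $f_N$ is bounded, it
also converges in the quadratic Wasserstein metric. By the last display, the distributions of $P(x)/x$ on $[1,T]$ therefore
satisfy Cauchy's criterion in this complete metric. So they converge weakly, together with their first two moments. The
limit has mean $0$ because each $f_N$ has, and its second moment is $3C_{\cB}$ by \eqref{main} and partial integration. \qed


\section{Proofs of Theorems 2 and 3}

We call a smooth function \emph{flat} at a point if it vanishes there to infinite order. We write
$Q_z=\nabla^2(\frac12H^2)(z)$ for all $z\ne0$. This function is homogeneous of degree $0$, and $H^2(z)=Q_z[z]$.

\begin{lem}
Suppose that no centred ellipsoid has contact of infinite order with $\cB$. Then there is $\gamma_0>0$ such that
$$
\meas\Bigl\{\xi\in\Sigma:\min_{t\in\R}\|Q_\xi-tB\|\le y\Bigr\}\ll y^{\gamma_0},
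$$
uniformly for $0<y\le1$ and for all real symmetric matrices $B\ne0$.
\end{lem}

\proof
We use the scalar product $\langle B,B'\rangle=\operatorname{tr}(BB')$ and may assume that $\langle B,B\rangle=1$. Put
$$
t_B(z)=\langle Q_z,B\rangle,\qquad\Phi_B(z)=Q_z-t_B(z)B .
$$
The minimum in the lemma is $\asymp\|\Phi_B(\xi)\|$.

Suppose that the restriction of $\Phi_B$ to $\Sigma$ is flat at some point $\xi$. By homogeneity $\Phi_B$ itself is flat at
$\xi$. The matrix $B$ is invertible because $Q_\xi$ is. Since the third derivatives of $H^2$ are symmetric, the functions
$$
B_{ij}\,\partial_mt_B-B_{mj}\,\partial_it_B
$$
are flat at $\xi$. We multiply by $(B^{-1})_{ji}$ and sum over $i$ and $j$, and find that $(d-1)\partial_mt_B$ is flat for
every $m$. Hence $Q_z-Q_\xi$ is flat at $z=\xi$, and so is $H^2(z)-Q_\xi[z]$. The Taylor series of a Legendre transform is
determined by that of the original function at the corresponding point. So $F^2(z)-Q_\xi^{-1}[z]$ is flat at
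$\xi_*\in\partial\cB$, contrary to our assumption.

Thus for each pair $(\xi_0,B_0)$ we can find local coordinates on $\Sigma$, an entry $\varphi_B$ of $\Phi_B$ and an integer
$j\ge0$ such that $|\partial_1^j\varphi_B(\xi)|\gg1$ for all $(\xi,B)$ near $(\xi_0,B_0)$. Now recall the elementary fact
that, if $|f^{(j)}|\gg1$ on an interval and $j\ge1$, then the set where $|f|\le y$ has measure $O(y^{1/j})$. If $j=0$, this
set is empty for small $y$. The lemma follows by Fubini's theorem and the compactness of the set of pairs $(\xi,B)$.
\qed

\bigskip

\noindent{\it Proof of Theorem 2.}
There are $O(J^{d^2})$ integral matrices with $\|B\|\le J$. By Lemma 8,
$$
\meas\cR(J,\gamma)\ll J^{d^2-\gamma\gamma_0},
$$
which gives \eqref{D} for large $\gamma$. If $\partial\cB$ is analytic, then $F$ is analytic on the connected set
$\R^d\setminus\{0\}$. In that case contact of infinite order forces $F=F_0$, so that $\cB$ is a centred ellipsoid. \qed

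\bigskip

\begin{lem}
Suppose that $\cB$ is described by finitely many polynomial inequalities with real algebraic coefficients. Then the
numbers $H(k)$, $k\in\Z^3$, are algebraic, and $\Delta_N\gg N^{-\gamma_1}$ for some $\gamma_1=\gamma_1(\cB)>0$.
\end{lem}

\proof
Every real algebraic number can be specified by polynomial equations and inequalities over $\Z$. By the
Tarski--Seidenberg theorem \cite[Section 5.2]{BCR}, the relation $y=H(k)$ is therefore equivalent to a Boolean combination
of sign conditions on finitely many polynomials $p_i(k,y)$ with integer coefficients. Fix $k\in\Z^3$. Some $p_i(k,\cdot)$
which is not identically zero must vanish at $H(k)$, for otherwise the relation would hold on an interval of values of $y$.
So $H(k)$ is a root of a non-zero integral polynomial of bounded degree, whose coefficients are bounded by a fixed power of
$2+|k|$. The bound for $\Delta_N$ is now Liouville's inequality for the difference of two distinct algebraic numbers.
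\qed

\bigskip

\noindent{\it Proof of Theorem 3.}
We first verify \eqref{D}.

\medskip

(Case 1) Suppose that $\cB$ is not a centred ellipsoid. The function $F$ is smooth and semi-algebraic on
$\R^3\setminus\{0\}$, hence analytic \cite[Section 8.1]{BCR}. So Theorem 2 applies.

\medskip

(Case 2) Suppose that $\cB$ is a centred ellipsoid. Then $Q_\xi=Q$ is constant, and its entries are algebraic by Lemma 9.
Since $F^2=Q^{-1}[\,\cdot\,]$ and $\cB$ is not rational, some ratio $Q_{ij}/Q_{11}$ is irrational. If $\cR(J,\gamma)$ is not
empty and $J$ is large, then
$$
\frac{Q_{ij}}{Q_{11}}-\frac{B_{ij}}{B_{11}}\ll J^{-\gamma}
$$
for some integers $B_{ij}$ and $B_{11}$ with $0<|B_{11}|\le J$. For large $\gamma$ this contradicts Liouville's theorem. So
$\cR(J,\gamma)$ is empty for large $J$, and \eqref{D} holds.

\medskip

We can now use \eqref{final} with $N=T^{1/(4+2\gamma_1)}$. By Lemma 9 we have $N^2\Delta_N^{-1}\ll T^{1/2}$, so each error term
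in \eqref{final} saves a power of $T$. Summation over dyadic intervals completes the proof. \qed

\bigskip

\noindent{\bf Remark.} Theorem 3 applies, for example, to each of the bodies
\begin{gather*}
z_1^4+z_2^4+z_3^4+z_1^2+z_2^2+z_3^2\le1,\qquad z_1^2+z_2^2+\sqrt2\,z_3^2\le1,\\
(z_1-\tfrac12)^2+z_2^2+z_3^2\le1 .
\end{gather*}
By Theorem 2, the logarithm in \eqref{Jarnik} disappears whenever a ball is dilated about an interior point other than its
centre. The argument of Case 2 shows that \eqref{D} holds for a centred ellipsoid as soon as one ratio $Q_{ij}/Q_{11}$ is
neither rational nor a Liouville number. We make no assertion about irrational centred ellipsoids which violate \eqref{D}.

\end{document}
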